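\documentclass[11pt]{article}
\usepackage{a4wide,amssymb,amsmath,amsthm}

\def\prob#1#2#3{\begin{description}\item[\it Name]#1\item[\it Instance]#2\item[\it Output]#3\end{description}}
\def\TwoSpin{\textsc{PlanarTwoSpin}}
\def\Ising{\textsc{PlanarIsing}}
\def\NP{\mathrm{NP}}
\def\RP{\mathrm{RP}}
\def\R{\mathbb{R}}
\def\av#1{\langle #1\rangle}
\let\epsilon=\varepsilon
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\title{The computational threshold\\ for planar two-state spin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
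We determine the threshold for approximating the partition function of an antiferromagnetic two-state spin system, with edge weights $\beta,\gamma$ and arbitrary activity, on planar graphs of degree at most~$4$. There is a deterministic fully polynomial approximation scheme if $\beta\gamma>3-2\sqrt2$, and approximation is NP-hard if $\beta\gamma<3-2\sqrt2$. Thus the threshold is Onsager's critical point for the square lattice, rather than the tree threshold $\beta\gamma=1/4$ that governs general graphs. For degree at most~$3$, it is the critical point of the hexagonal lattice. The algorithm also applies to planar spin glasses. It rests on an inequality, valid on every graph, which bounds the covariances of an Ising model with arbitrary signs and fields by those of the zero-field ferromagnet.
\end{abstract}

\section{Introduction}

A two-state spin system on a graph $G=(V,E)$ is specified by edge weights $\beta$ and $\gamma$ and an activity~$\lambda$. A \emph{configuration} gives each vertex spin $0$ or spin~$1$. Its weight has a factor $\beta$ for each edge with two $0$-spins, a factor $\gamma$ for each edge with two $1$-spins, and a factor $\lambda$ for each $1$-spin. The \emph{partition function} $Z_{\beta,\gamma,\lambda}(G)$ is the total weight of all configurations. The system is \emph{antiferromagnetic} if $\beta\gamma<1$. It is the \emph{Ising model} if $\beta=\gamma$, and the \emph{hard-core model} if $\beta=1$ and $\gamma=0$.

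On general graphs of bounded degree, approximating the partition function becomes hard at the point where the infinite regular tree has a phase transition. This paper asks which phase transition plays that role when the input is planar.

\subsection{Previous work}

For general graphs of degree at most $\Delta$, work of Weitz~\cite{Weitz}, Sinclair, Srivastava and Thurley~\cite{SST} and Li, Lu and Yin~\cite{LLY} gives approximation schemes for antiferromagnetic systems under the condition of uniqueness on trees. Sly and Sun~\cite{SS} and Galanis, \v Stefankovi\v c and Vigoda~\cite{GSV} prove hardness in the non-uniqueness region. In particular, every activity is tractable if $\sqrt{\beta\gamma}>(\Delta-2)/\Delta$, and some activities are intractable if $\sqrt{\beta\gamma}<(\Delta-2)/\Delta$. The hardness proofs use random expanders, so they say nothing about planar graphs.

Goldberg, Jerrum and McQuillan~\cite{GJM} showed that hardness can survive planarity. They ruled out a fully polynomial randomised approximation scheme (FPRAS) on planar graphs of degree at most~$4$, unless $\NP=\RP$, in a region that contains the hard-core model with $\lambda\geq312$. Their contour arguments work only far from criticality: their conditions imply $\beta\gamma<0.028$.

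On the positive side, the zero-field Ising model can be evaluated exactly on planar graphs. Yin and Zhang~\cite{YZ} showed that, on planar graphs, strong spatial mixing gives a deterministic approximation scheme. Hayes~\cite{Hayes} used the spectral radius of planar graphs to pass the tree threshold when $\Delta$ is large. Recently, Guo and Zhang~\cite{GZ} classified two-state systems on planar graphs of unbounded degree when the activity is sufficiently small. As far as we know, no threshold has been located for bounded-degree planar graphs. For degree~$4$, the known algorithms that handle every activity stop at $\beta\gamma=1/4$.

\subsection{Our contribution}

Our main result (Theorem~\ref{thm:main}) locates the planar threshold for degrees $3$ and~$4$. The critical values of $\beta\gamma$ are as follows.
\begin{center}
\begin{tabular}{c|cc}
maximum degree & all graphs & planar graphs\\ \hline
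$3$ & $1/9\approx0.111$ & $7-4\sqrt3\approx0.072$\\
$4$ & $1/4=0.25$ & $3-2\sqrt2\approx0.172$
\end{tabular}
\end{center}
Above the planar value there is a deterministic approximation scheme for every activity. Below it, approximation is NP-hard. The two values are the critical points of the Ising model on the hexagonal lattice and on the square lattice~\cite{Onsager}. So these lattices are the worst cases among all planar graphs of their degree, including the graphs that grow exponentially and those on which the antiferromagnet is frustrated.

The proof has three parts. The first is a correlation inequality (Theorem~\ref{thm:compare}): on any graph, changing the signs of couplings and adding external fields can only decrease the absolute covariances of a zero-field Ising ferromagnet. For fields alone, this is a theorem of Ding, Song and Sun~\cite{DSS}. We follow their inductive scheme, and show that it can accommodate frustration. The inequality has consequences outside the plane. For example, together with~\cite{ABF} it shows that every spin glass on a finite subgraph of $\mathbb Z^d$ has exponentially decaying covariances, uniformly in the fields, if its couplings are bounded in absolute value by a subcritical ferromagnetic coupling.

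The second part bounds the correlations of a planar ferromagnet using the Kac--Ward matrix. The norm estimate is due to Lis~\cite{Lis}, and the device for extracting spin correlations is due to Kager, Lis and Meester~\cite{KLM}. We include proofs, since we need the conclusion for all finite planar graphs. Together, the first two parts give a form of strong spatial mixing, and hence an algorithm as in~\cite{YZ}.

The third part is the reduction. As in~\cite{GJM}, we replace each vertex of a cubic planar graph by a piece of lattice that has two phases. Instead of counting contours, we analyse this gadget through its planar dual. The dual model lies in the tractable region precisely when the gadget lies beyond the threshold. The mixing estimate behind the algorithm therefore also proves hardness, and this is why the two results meet.

We do not settle the boundary case, or the exact threshold for $\Delta\geq5$. Also, our threshold concerns the interaction $\beta\gamma$. For a strong interaction, such as that of the hard-core model, we do not determine exactly which activities are hard.

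\section{Preliminaries and statement of results}

All graphs are finite and simple. Fixed real parameters are assumed to be computable in polynomial time. An \emph{FPTAS} is a deterministic algorithm that approximates a quantity within a factor $e^\epsilon$, in time polynomial in $1/\epsilon$ and the length of the input. We study the following problem, where $\beta,\gamma>0$.

\prob{$\TwoSpin(\Delta,\beta,\gamma)$.}
{A planar graph $G$ of degree at most $\Delta$ and a rational $\lambda>0$.}
{The value $Z_{\beta,\gamma,\lambda}(G)$.}

We write $\TwoSpin(\Delta,\beta,\gamma,\lambda)$ for the version in which $\lambda$ is a fixed real. Define
\[
b_\Delta=\tan\Bigl(\frac\pi4\cdot\frac{\Delta-2}{\Delta}\Bigr),
\qquad\text{so that}\qquad b_3=2-\sqrt3,\quad b_4=\sqrt2-1 .
\]

\begin{theorem}\label{thm:main}
Let $\Delta\in\{3,4\}$, and suppose that $\beta,\gamma>0$ and $\beta\gamma<1$.
\begin{enumerate}
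\item[(i)] If $\sqrt{\beta\gamma}>b_\Delta$ then there is an FPTAS for $\TwoSpin(\Delta,\beta,\gamma)$, and for $\TwoSpin(\Delta,\beta,\gamma,\lambda)$ for every $\lambda>0$.
\item[(ii)] If $\sqrt{\beta\gamma}<b_\Delta$ then it is $\NP$-hard to approximate $\TwoSpin(\Delta,\beta,\gamma)$ within a factor~$2$. If $\beta\neq\gamma$, the same holds for the fixed activity $\lambda=(\beta/\gamma)^{\Delta/2}$.
\end{enumerate}
\end{theorem}

In case~(ii) there is therefore no FPRAS unless $\NP=\RP$. The condition $\beta\ne\gamma$ in its last sentence is needed, since $\beta=\gamma$ and $\lambda=1$ is the exactly solvable case.

It is convenient to work with spins $\pm1$. Given \emph{couplings} $J\in\R^E$ and \emph{fields} $h\in\R^V$, let
\[
Z(G;J,h)=\sum_{\sigma\in\{\pm1\}^V}\exp\Bigl(\sum_{uv\in E}J_{uv}\sigma_u\sigma_v+\sum_{v\in V}h_v\sigma_v\Bigr).
\]
Expectation in the corresponding Gibbs distribution is denoted by $\av{\cdot}_{J,h}$. Identifying the spins $0,1$ with $-1,+1$ gives
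\begin{equation}\label{eq:convert}
\begin{gathered}
Z_{\beta,\gamma,\lambda}(G)=(\beta\gamma)^{|E|/4}\lambda^{|V|/2}Z(G;J,h),\\
J_e=\tfrac14\log(\beta\gamma),\qquad h_v=\tfrac12\log\lambda+\tfrac14\deg(v)\log(\gamma/\beta).
\end{gathered}
\end{equation}
For these couplings,
\begin{equation}\label{eq:window}
b_\Delta<\sqrt{\beta\gamma}<1/b_\Delta\quad\Longleftrightarrow\quad\tanh|J_e|<\tan\frac{\pi}{2\Delta}.
\end{equation}

For $\rho\in(0,1)$, we say that $(G,J)$ satisfies the \emph{angle condition} with parameter $\rho$ if
\begin{equation}\label{eq:angle}
\sum_{e\ni v}\arctan\bigl(\tanh|J_e|\bigr)\leq\rho\,\frac\pi2\qquad\text{for every }v\in V.
\end{equation}
The condition is inherited by subgraphs. Our algorithm solves the following problem, in which the degrees, the signs of the couplings and the fields are unrestricted.

\prob{$\Ising(\rho)$.}
{A planar graph $G$ and positive rationals $e^{2J_e}$ and $e^{2h_v}$, such that \eqref{eq:angle} holds.}
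{The value $Z(G;J,h)$.}

\begin{theorem}\label{thm:alg}
For every $\rho\in(0,1)$ there is an FPTAS for $\Ising(\rho)$.
\end{theorem}

Theorem~\ref{thm:main}(ii) shows that the constant $\pi/2$ in~\eqref{eq:angle} cannot be increased, unless $\mathrm P=\NP$. The correlation inequality behind Theorem~\ref{thm:alg} is the following.

\begin{theorem}\label{thm:compare}
Let $G=(V,E)$ be any graph, and let $J\in\R^E$ and $h,h'\in\R^V$. Suppose that $K_e\geq|J_e|$ for every edge $e$ and $H_v\geq|h_v-h'_v|/2$ for every vertex~$v$. Then, for all vertices $o$ and $w$,
\begin{align}
\bigl|\av{\sigma_o}_{J,h}-\av{\sigma_o}_{J,h'}\bigr|&\leq2\av{\sigma_o}_{K,H},\label{eq:compare}\\
\bigl|\Cov_{J,h}(\sigma_o,\sigma_w)\bigr|&\leq\av{\sigma_o\sigma_w}_{K,0}.\label{eq:cov}
\end{align}
\end{theorem}

\section{Comparison with the ferromagnet}

The idea is to remove the disagreement between $h$ and $h'$ one vertex at a time. We write the pair of Gibbs distributions as a mixture of two kinds of pairs. In the first kind, a vertex $v$ is pinned to opposite spins. In the second kind, the two fields at $v$ agree. The ferromagnet has a decomposition of the same form, and we show that it gives the largest possible weight to the first kind.

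For a point $P=(p,p')\in(0,1)^2$, define
\[
\gap(P)=\frac14\log\frac{p(1-p')}{p'(1-p)} .
\]
If $p$ and $p'$ are the probabilities of $+1$ for spins with means $\tanh a$ and $\tanh a'$, then $\gap(P)=(a-a')/2$.

\begin{lemma}\label{lem:split}
Suppose that $0\leq y<z=\gap(P)$. Then $P=(1-\xi)(1,0)+\xi Q$ for some $Q\in(0,1)^2$ and some $\xi$ satisfying
\[
\gap(Q)=y\qquad\text{and}\qquad\frac{1+e^{2y}}{1+e^{2z}}\leq\xi<1 .
\]
\end{lemma}

\begin{proof}
Write $P=(1-u,w)$, $Y=e^{2y}$ and $T=e^{2z}$, so that $(1-u)(1-w)=T^2uw$. Since $(1-u)(1-w)\leq(1-\sqrt{uw})^2$, we have $uw\leq(1+T)^{-2}$. Let
\[
f(\xi)=(\xi-u)(\xi-w)-Y^2uw=\xi^2-\xi+uw\bigl((T^2-1)\xi-(Y^2-1)\bigr).
\]
This quadratic is negative at $\max(u,w)$ and positive at~$1$, so its larger root $\xi$ lies strictly between these values. The point $Q=(1-u/\xi,\,w/\xi)$ is then in $(0,1)^2$, has gap $y$, and gives the required decomposition.

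For $\xi_*=(1+Y)/(1+T)$ we have
\[
f(\xi_*)=(1+Y)(T-Y)\Bigl(uw-\frac1{(1+T)^2}\Bigr)\leq0 ,
\]
so $\xi\geq\xi_*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compare}]
We prove \eqref{eq:compare} by induction on $|V|$ and, for a given $|V|$, on the size of the support of~$H$. If $H=0$, both sides vanish. Otherwise choose $v$ with $t=H_v>0$, and let $H^\circ$ be obtained from $H$ by setting $H^\circ_v=0$.

\medskip\noindent\emph{The ferromagnet.}
Define $y_0\geq0$ by $\tanh y_0=\av{\sigma_v}_{K,H^\circ}$, and let
\[
M^\circ=\av{\sigma_o}_{K,H^\circ},\qquad M^+=\av{\sigma_o\mid\sigma_v=+1}_{K,H},\qquad
\xi_0=\frac{1+e^{2y_0}}{1+e^{2y_0+2t}} .
\]
The Griffiths inequalities give $M^+\geq M^\circ$. Once $\sigma_v$ is given, the field at $v$ has no effect. The probability that $\sigma_v=-1$ is $\xi_0$ times as large with fields $H$ as with fields $H^\circ$. Hence
\begin{equation}\label{eq:ferro}
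\av{\sigma_o}_{K,H}=(1-\xi_0)M^++\xi_0M^\circ .
\end{equation}

\medskip\noindent\emph{The two signed systems.}
Let $m_\pm=\av{\sigma_o\mid\sigma_v=\pm1}_{J,h}$ and define $m'_\pm$ similarly from $h'$. Consider the affine function
\[
\Phi(q,q')=qm_++(1-q)m_--q'm'_+-(1-q')m'_- .
\]
The left-hand side of \eqref{eq:compare} is $|\Phi(P)|$, where $P$ is the pair of probabilities that $\sigma_v=+1$ in the two systems.

We first claim that
\begin{equation}\label{eq:corner}
|\Phi(1,0)|\leq2M^+ .
\end{equation}
If $o=v$, both sides equal~$2$. Otherwise $\Phi(1,0)$ compares two systems on $G-v$, whose fields at a vertex $w$ are $h_w+J_{vw}$ and $h'_w-J_{vw}$. (Couplings of non-edges are zero.) These differ by at most $2(H_w+K_{vw})$. The ferromagnet on $G-v$ with fields $H_w+K_{vw}$ is the one that defines $M^+$, so \eqref{eq:corner} follows by induction.

Next, replace both $h_v$ and $h'_v$ by the same real number $s$. The means of $\sigma_v$ become $\tanh(s+a)$ and $\tanh(s+a')$, for constants $a$ and $a'$. Let $y=(a-a')/2$. The induction hypothesis applies to this pair of systems, with $H^\circ$ in place of~$H$. Applying it to the vertex $v$, with $s=-(a+a')/2$, gives $|y|\leq y_0$. Applying it to the vertex $o$, for every $s$, gives $|\Phi|\leq2M^\circ$ on the curve $\{Q\mid\gap(Q)=y\}$.

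The closure of this curve contains $(0,0)$ and $(1,1)$. As $\Phi$ is affine, the same bound holds on the diagonal, where the gap is~$0$. Since the gap is increasing in the first coordinate, it then follows that
\begin{equation}\label{eq:lens}
|\Phi(Q)|\leq2M^\circ\quad\text{whenever $\gap(Q)$ lies between $0$ and $y$.}
\end{equation}

\medskip\noindent\emph{Comparing the weights.}
Let $z=\gap(P)=y+(h_v-h'_v)/2$. By exchanging $h$ and $h'$ if necessary, we may assume $z\geq0$. Note that $y$ may be negative. Let $y^+=\max(y,0)$, so that $y^+\leq y_0$ and $z\leq y^++t$.

If $z\leq y^+$, then $|\Phi(P)|\leq2M^\circ$ by \eqref{eq:lens}, and we are done by \eqref{eq:ferro}. Otherwise, Lemma~\ref{lem:split} gives $P=(1-\xi)(1,0)+\xi Q$ with $\gap(Q)=y^+$ and
\[
\xi\geq\frac{1+e^{2y^+}}{1+e^{2y^++2t}}\geq\xi_0 .
\]
The second inequality holds because the fraction is decreasing in $y^+$. By \eqref{eq:corner} and \eqref{eq:lens},
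\[
|\Phi(P)|\leq2(1-\xi)M^++2\xi M^\circ\leq2(1-\xi_0)M^++2\xi_0M^\circ=2\av{\sigma_o}_{K,H}.
\]
This proves \eqref{eq:compare}.

For \eqref{eq:cov}, let $h'$ exceed $h$ by $2t$ at the vertex $w$ only, and let $H$ equal $t$ at $w$ and $0$ elsewhere. Divide \eqref{eq:compare} by $2t$ and let $t\to0$.
\end{proof}

\section{Decay of correlations in planar graphs}

In this section we prove the following bound. Let $C_\rho=2/(\rho(1-\rho))$.

\begin{proposition}\label{prop:decay}
Suppose that $G$ is planar and that $(G,J)$ satisfies the angle condition with parameter~$\rho$. Then, for all fields $h$ and all vertices $u$ and $v$,
\[
|\Cov_{J,h}(\sigma_u,\sigma_v)|\leq C_\rho\,\rho^{\dist(u,v)} .
\]
\end{proposition}

\subsection{The Kac--Ward matrix}

Draw a graph in the plane with straight edges and no three vertices collinear. Edges may cross. Define a matrix $P$, indexed by directed edges, as follows. If $g$ starts where $e$ ends, and is not the reverse of $e$, then $P_{e,g}=\exp(i\angle(e,g)/2)$, where $\angle(e,g)\in(-\pi,\pi)$ is the angle through which one turns in passing from $e$ to~$g$. All other entries are zero.

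For a set $F$ of edges, let $\partial F$ be the set of vertices of odd degree in $F$, and let $\mathrm{cr}(F)$ be the number of pairs of edges in $F$ that cross. The Kac--Ward formula~\cite{KW}, in the form that allows crossings~\cite{KLM,CCK}, states that for any real weights $w_e$ on the undirected edges,
\begin{equation}\label{eq:KW}
\det\bigl(I-\diag(w)P\bigr)=\Bigl(\sum_{F:\,\partial F=\emptyset}(-1)^{\mathrm{cr}(F)}\prod_{e\in F}w_e\Bigr)^2 .
\end{equation}

\begin{lemma}[Lis~\cite{Lis}]\label{lem:norm}
Suppose that $x_e>0$ and that $\sum_{e\ni v}\arctan x_e\leq\rho\pi/2$ for every~$v$. Let $D=\diag(\sqrt{x_e})$. Then $DPD$ has operator norm at most~$\rho$.
\end{lemma}

\begin{proof}
Permute the rows by reversing each directed edge. The matrix becomes block diagonal, with one block for each vertex. Suppose that the edges leaving a vertex have directions $0\leq\phi_1<\dots<\phi_d<2\pi$ and weights $x_1,\dots,x_d$. The turn from the reverse of edge $j$ to edge $k\ne j$ is $\phi_k-\phi_j-\pi\sgn(k-j)$. Up to multiplication by diagonal unitary matrices, the block is therefore the real skew-symmetric matrix
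\[
S_{jk}=\sgn(k-j)\sqrt{x_jx_k}.
\]
The norm of $S$ is the largest $\nu\geq0$ for which $i\nu$ is an eigenvalue.

The principal minors of $S$ of odd order vanish. The principal minor on an even set $T$ is $\prod_{j\in T}x_j$, since an even-order skew-symmetric matrix with ones above the diagonal has determinant~$1$. So, for $\nu>0$,
\[
i^{-d}\det(i\nu I-S)=\operatorname{Re}\prod_j(\nu+ix_j)
=\cos\Bigl(\sum_j\arctan\frac{x_j}\nu\Bigr)\prod_j|\nu+ix_j| .
\]
If $\nu>\rho$ then, by concavity, $\arctan(x_j/\nu)<\arctan(x_j/\rho)\leq(\arctan x_j)/\rho$. The argument of the cosine is then less than $\pi/2$, so $i\nu$ is not an eigenvalue.
\end{proof}

\subsection{Spin correlations}

\begin{proof}[Proof of Proposition~\ref{prop:decay}]
By Theorem~\ref{thm:compare}, it suffices to bound $\av{\sigma_u\sigma_v}_{|J|,0}$. We may assume that $\dist(u,v)\geq2$, since otherwise the bound is trivial. We may also delete edges with $J_e=0$. Let $x_e=\tanh|J_e|$, and for weights $w$ let
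\[
Y_A(w)=\sum_{F:\,\partial F=A}\ \prod_{e\in F}w_e .
\]
The high-temperature expansion gives $\av{\sigma_u\sigma_v}_{|J|,0}=Y_{\{u,v\}}(x)/Y_\emptyset(x)$.

Take a straight-line drawing of $G$ without crossings, and perturb it so that no three vertices are collinear. Let $P$ be its matrix. Add the segment $uv$ as a new edge of weight $t$. Obtain $x'$ from $x$ by negating the weights of the edges that this segment crosses. When the new edge is used, these signs cancel the crossing signs. So, for the enlarged graph with weights $x'$ and $t$, the right-hand side of \eqref{eq:KW} is
\[
\bigl(Y_\emptyset(x')+t\,Y_{\{u,v\}}(x)\bigr)^2 .
\]

Conjugate the matrix on the left-hand side of \eqref{eq:KW} by $D$ on the old edges, and list the two new directed edges last. It becomes
\[
\begin{pmatrix}I-B&-W\\-tU&I_2\end{pmatrix},\qquad B=\diag(\sgn x')\,DPD .
\]
By Lemma~\ref{lem:norm}, $\|B\|\leq\rho$. In particular $Y_\emptyset(x')^2=\det(I-B)\neq0$. Taking the Schur complement and comparing coefficients of $t$, we get
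\begin{equation}\label{eq:trace}
\frac{2\,Y_{\{u,v\}}(x)}{Y_\emptyset(x')}=-\operatorname{tr}\bigl(U(I-B)^{-1}W\bigr)=-\sum_{j\geq0}\operatorname{tr}(UB^jW).
\end{equation}

Consider the new edge directed from $u$ to~$v$. Its row in $U$ is supported on the edges leaving~$v$, and its column in $W$ is supported on the edges entering~$u$. The entry for an edge $e$ has modulus $\sqrt{x_e}$. Both vectors have squared norm at most~$2$, because $x_e\leq(4/\pi)\arctan x_e$. The corresponding diagonal entry of $UB^jW$ therefore has modulus at most $2\rho^j$. This entry is a sum over walks with $j+1$ edges from $v$ to~$u$, so it vanishes unless $j+1\geq\dist(u,v)$. The same holds for the other direction.

Finally, $|Y_\emptyset(x')|\leq Y_\emptyset(x)$. So \eqref{eq:trace} gives
\[
\av{\sigma_u\sigma_v}_{|J|,0}\leq\frac{Y_{\{u,v\}}(x)}{|Y_\emptyset(x')|}
\leq\frac{2\rho^{\dist(u,v)-1}}{1-\rho}.\qedhere
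\]
\end{proof}

\section{The approximation scheme}

A ball in a planar graph can have exponentially many vertices, so Proposition~\ref{prop:decay} need not give summable correlations. This does not matter. The errors become negligible at logarithmic radius, and a planar ball of logarithmic radius has logarithmic treewidth.

\begin{lemma}\label{lem:ball}
Under the hypotheses of Proposition~\ref{prop:decay}, let $U$ be the set of vertices within distance $r$ of a vertex~$o$, and let $E'$ be the set of edges with exactly one end in~$U$. For any fields, the means of $\sigma_o$ in the models on $G$ and on $G[U]$ differ by at most $C_\rho\,\rho^r\sum_{e\in E'}|J_e|$.
\end{lemma}

\begin{proof}
Condition on the spins outside~$U$. The result is the model on $G[U]$ with fields $h+\delta$, where $\delta$ is supported on the vertices at distance $r$ from~$o$, and $\sum_w|\delta_w|\leq\sum_{e\in E'}|J_e|$. In the model on $G[U]$,
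\[
\frac{d}{ds}\av{\sigma_o}_{J,h+s\delta}=\sum_w\delta_w\Cov_{J,h+s\delta}(\sigma_o,\sigma_w).
\]
Apply Proposition~\ref{prop:decay} to $G[U]$, integrate over $0\leq s\leq1$, and average over the conditioning.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Let $n=|V|$ and $\eta=\epsilon/(8n)$, where $\epsilon<1$. Let $L$ be the length of the input. Since $\sum_e|J_e|=O(L)$, we can choose $r=O(\log(L/\epsilon))$ so that $C_\rho\,\rho^r\sum_e|J_e|\leq\eta$.

Choose a vertex $o$, and let $U$ be the ball of radius $r$ around it. A planar graph of radius $r$ has a tree decomposition of width $O(r)$, which can be found in polynomial time~\cite{Eppstein}. So dynamic programming computes the distribution of $\sigma_o$ in $G[U]$ exactly, in time $2^{O(r)}L^{O(1)}$. Choose a spin $s$ whose probability $\hat p$ in this distribution is at least $1/2$. By Lemma~\ref{lem:ball}, its probability $p$ in $G$ satisfies $|\log(p/\hat p)|\leq2\eta$. Also,
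\[
Z(G;J,h)=p^{-1}e^{sh_o}Z(G-o;J,h'),\qquad h'_w=h_w+sJ_{ow}.
\]
The instance on $G-o$ is planar and satisfies the angle condition. Repeat this step, with the same~$r$, until no vertices remain. All numbers that arise have polynomial length. Replacing each $p$ by $\hat p$ changes the logarithm of the product by at most $2n\eta=\epsilon/4$. The other factors are square roots of rationals, and are evaluated numerically.
\end{proof}

Changing every coupling and field by at most $\eta$ changes $\log Z(G;J,h)$ by at most $\eta(|E|+|V|)$. So, after increasing $\rho$ slightly, Theorem~\ref{thm:alg} also applies to models of bounded degree whose parameters are polynomial-time computable reals. By \eqref{eq:convert} and \eqref{eq:window}, we obtain the following.

\begin{corollary}\label{cor:window}
Let $\Delta\geq3$, and suppose that $b_\Delta<\sqrt{\beta\gamma}<1/b_\Delta$. Then there is an FPTAS for $\TwoSpin(\Delta,\beta,\gamma)$, and for $\TwoSpin(\Delta,\beta,\gamma,\lambda)$ for every $\lambda>0$.
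\end{corollary}

\section{The gadget}

For the rest of the paper, fix $\Delta\in\{3,4\}$ and a real $J>0$ such that
\begin{equation}\label{eq:super}
x=\tanh J>\tan\frac\pi{2\Delta}.
\end{equation}
Implied constants may depend on $\Delta$ and $J$.

Consider the lattice on $\mathbb Z^2$ with all horizontal unit edges, and with the following vertical unit edges. If $\Delta=4$, take all of them. If $\Delta=3$, join $(i,j)$ to $(i,j+1)$ only when $i+j$ is even; this gives the hexagonal lattice, drawn as a brick wall. In both cases the lattice is bipartite and invariant under translation by $(2,0)$. Each face has $\Delta^*=2\Delta/(\Delta-2)$ edges.

Given $q\geq2$ and an even $d\geq12$, the gadget $\Gamma$ consists of the vertices and edges of all faces contained in the rectangle $[0,(q+2)d]\times[0,d]$. Its outer boundary is a cycle that contains the bottom side of the rectangle. We refer to the vertex $(i,0)$ simply as~$i$. The \emph{terminals} are the vertices $t_j=jd+1$ for $1\leq j\leq q$. Each terminal has degree $\Delta-1$.

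In this section $\av\cdot$ refers to the model on $\Gamma$ with coupling $J$ and no field, and $\sigma_A=\prod_{a\in A}\sigma_a$. By symmetry, $\av{\sigma_A}=0$ when $|A|$ is odd. The next proposition says that the terminals behave as if the gadget chose a uniform phase $s=\pm1$, and then gave them independent spins with mean $ms$.

\begin{proposition}\label{prop:gadget}
There are constants $m_0>0$ and $\kappa\in(0,1)$, independent of $q$ and $d$, such that $m=\av{\sigma_{t_1}\sigma_{t_2}}^{1/2}$ satisfies $m\geq m_0$, and every even set $A$ of terminals satisfies
\[
\bigl|\log\av{\sigma_A}-|A|\log m\bigr|=O(q^2d^2\kappa^d).
\]
\end{proposition}

We prove the proposition at the end of the section.

\subsection{The dual model}

Let $\tau$ assign a sign to each edge of the outer boundary. We think of it as the sign on the outer side of that edge. Given signs $\zeta$ on the inner faces, let $F(\zeta)$ be the set of edges whose two sides have different signs. Define
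\[
Z^*(\tau)=\sum_\zeta x^{|F(\zeta)|}.
\]
Let $e_i$ be the edge from $i$ to $i+1$ on the bottom side, and write $\tau_i$ for its sign. For an even set $A$ of bottom vertices, let $\tau^A$ give $e_i$ the sign $(-1)^{|\{a\in A\mid a\leq i\}|}$, and give all other boundary edges the sign $+1$.

With boundary signs $\tau^A$, the map $\zeta\mapsto F(\zeta)$ is a bijection onto the edge sets $F$ with $\partial F=A$. Indeed, counting sign changes around each vertex gives $\partial F(\zeta)=A$; the map is injective; and the number of such $F$ is $2$ raised to the number of inner faces. The high-temperature expansion now gives the Kramers--Wannier identities
\begin{equation}\label{eq:dual}
\av{\sigma_A}=\frac{Z^*(\tau^A)}{Z^*(\tau^\emptyset)},\qquad
Z(\Gamma;J,0)=2^{|V(\Gamma)|}(\cosh J)^{|E(\Gamma)|}Z^*(\tau^\emptyset).
\end{equation}

Let $\Gamma^*$ be the planar graph whose vertices are the inner faces of $\Gamma$, two being adjacent if they share an edge. It has degree at most $\Delta^*$. Up to the factor $x^{|E(\Gamma)|/2}$, the sum $Z^*(\tau)$ is an Ising partition function on $\Gamma^*$. Its coupling $J^*$ is given by $e^{-2J^*}=x$, and each boundary edge $e$ adds a field $J^*\tau_e$ to its inner face. By \eqref{eq:super},
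\[
\arctan(\tanh J^*)=\arctan\frac{1-x}{1+x}=\frac\pi4-\arctan x<\frac\pi4-\frac\pi{2\Delta}=\frac\pi{2\Delta^*}.
\]
Thus \emph{the dual model satisfies the angle condition}, with a parameter $\rho<1$ that does not depend on $q$ or~$d$. In particular, by \eqref{eq:dual} and Theorem~\ref{thm:alg}, there is an FPTAS for $m$ and for $Z(\Gamma;J,0)$.

\subsection{Flipping a boundary sign has a local effect}

Let $R_i(\tau)$ be the change in $\log Z^*(\tau)$ when the sign $\tau_i$ is flipped. Note that $|R_i(\tau)|\leq\log(1/x)$.

\begin{lemma}\label{lem:local}
There is a $\kappa\in(0,1)$ with the following property. Let $i$ and $i'$ be integers in $[d,(q+1)d]$ of the same parity, let $0\leq r\leq d$, and let $s\in\{\pm1\}$. If $\tau_{i+j}=s\,\tau'_{i'+j}$ for all $|j|<r$, then $|R_i(\tau)-R_{i'}(\tau')|=O(\kappa^r)$.
\end{lemma}

\begin{proof}
We may assume $r\geq12$. Let $f_i$ be the inner face containing $e_i$. Then $e^{R_i(\tau)}$ is the mean of $x^{\tau_i\zeta_{f_i}}$ in the dual model. So $R_i(\tau)$ is a fixed Lipschitz function of the mean of $\tau_i\zeta_{f_i}$.

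Consider the ball of radius $r'=\lfloor r/4\rfloor-1$ around $f_i$ in $\Gamma^*$. The only boundary edges on its faces are edges $e_{i+j}$ with $|j|<r$. Translation by $i'-i$ maps this ball to the corresponding ball around $f_{i'}$, and multiplies its fields by~$s$. Hence $\tau_i\zeta_{f_i}$ and $\tau'_{i'}\zeta_{f_{i'}}$ have the same mean in the models on the two balls. By Lemma~\ref{lem:ball}, restricting to a ball changes each mean by $O(r^2\rho^{r'})$. Any $\kappa\in(\rho^{1/4},1)$ will do.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gadget}]
Write $L(A)=\log\av{\sigma_A}$. All points that we consider are odd integers in $[d,(q+1)d]$. By \eqref{eq:dual}, $L(A)$ is the sum of the changes $R_i$ along any sequence of flips from $\tau^\emptyset$ to $\tau^A$.

\medskip\noindent\emph{Translating a pair.}
We can obtain $\tau^{\{a,a+d\}}$ by flipping $e_a,\dots,e_{a+d-1}$ in order. For two different values of~$a$, the corresponding steps are translates of each other. So Lemma~\ref{lem:local} gives
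\begin{equation}\label{eq:translate}
L(\{a,a+d\})=L(\{t_1,t_2\})+O(d\kappa^d).
\end{equation}

\medskip\noindent\emph{Moving a point.}
To move a point $a\in A$ to $a+2\notin A$, we flip $e_a$ and then $e_{a+1}$. Suppose that all other points of $A$ are at distance greater than $r$ from~$a$, where $r\leq d$. Near $a$, the boundary signs then have a single change, at~$a$, so they are determined up to a global sign. Let $\omega$ be the effect of these two flips for one fixed sign pattern whose only change along the bottom side is at~$t_1$. By Lemma~\ref{lem:local},
\begin{equation}\label{eq:move}
L\bigl((A\setminus\{a\})\cup\{a+2\}\bigr)=L(A)+\omega+O(\kappa^r).
\end{equation}
Starting from $\{t_1,t_2\}$, move $t_2$ and then $t_1$. By \eqref{eq:move}, $L$ changes by $2\omega+O(\kappa^d)$. By \eqref{eq:translate}, it changes by $O(d\kappa^d)$. Hence $\omega=O(d\kappa^d)$.

\medskip\noindent\emph{The lower bound on $m$.}
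We have $L(\{t_1,t_1+2\})\geq-2\log(1/x)$. Move the second point repeatedly until it reaches~$t_2$. The error terms in \eqref{eq:move} form a convergent geometric series, and $d|\omega|$ is bounded. So $2\log m=L(\{t_1,t_2\})$ is bounded below by a constant.

\medskip\noindent\emph{General sets.}
For $i<j$, start from $\{t_i,t_{i+1}\}$ and make at most $qd/2$ moves to reach $\{t_i,t_j\}$. By \eqref{eq:translate} and \eqref{eq:move},
\[
L(\{t_i,t_j\})=2\log m+O(qd^2\kappa^d).
\]
Finally, let $A=\{a_1<\dots<a_{2k}\}$ be a set of terminals. Obtain $\tau^A$ by flipping the edges between $a_1$ and $a_2$, then those between $a_3$ and $a_4$, and so on. When an edge is flipped, all edges flipped for earlier pairs are at distance at least $d$ from it. So Lemma~\ref{lem:local} gives
\[
L(A)=\sum_{j=1}^kL(\{a_{2j-1},a_{2j}\})+O(qd\kappa^d)=2k\log m+O(q^2d^2\kappa^d).\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

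It is NP-hard to compute the size $\alpha(G)$ of a maximum independent set in a cubic planar graph~\cite{Mohar}. Following Barahona~\cite{Barahona}, we express $\alpha(G)$ as a ground-state energy. For $s\in\{\pm1\}^{V(G)}$, let
\[
\mathcal E(s)=\sum_{uv\in E(G)}s_us_v+\sum_{u\in V(G)}s_u .
\]
Suppose that $G$ has $n$ vertices, and that $X=\{u\mid s_u=+1\}$ spans $e(X)$ edges. Then $\mathcal E(s)=4(e(X)-|X|)+n/2$. Deleting one end of each spanned edge shows that $|X|-e(X)\leq\alpha(G)$, with equality for a maximum independent set. Hence
\begin{equation}\label{eq:ground}
\min_s\mathcal E(s)=n/2-4\alpha(G).
\end{equation}

\subsection{The reduction with a field on selected vertices}

In the next lemma, the number of vertices is fixed before the field is chosen. We will need this when $\beta=\gamma$.

\begin{lemma}\label{lem:reduction}
Fix $0<y_-<y_+<1$. There is a polynomial-time algorithm that works in three stages.
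\begin{enumerate}
\item Given a cubic planar graph $G$ with $n$ vertices, it outputs an integer $N=n^{O(1)}$.
\item Given polynomially many bits of a real $h$ with $y_-\leq\tanh|h|\leq y_+$, it outputs a planar graph $G'$ with $N$ vertices and degree at most~$\Delta$, and a set $F$ of vertices of degree $\Delta-1$.
\item Given a number within $2$ of $\log Z(G';-J,h\mathbf 1_F)$, it outputs $\alpha(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Negating all spins shows that the sign of $h$ is immaterial, so assume $h<0$, and let $y=\tanh|h|$. Let $c_1=1+\artanh y_+$ and $c_2=\min(1-x,1-y_+)$. Choose integers $k$ and $q$, both $O(n)$, such that
\[
k\,xm_0^2\geq(c_1+5)n,\qquad q\geq3k+\frac{kJ+c_1}{m_0y_-}.
\]
Choose $d=O(nq)$ so that the error in Proposition~\ref{prop:gadget} is at most $(c_2/2)^{nq}/(2n)$. This determines $\Gamma$, and we output $N=n|V(\Gamma)|$.

Let $a=k\artanh(xm^2)$, so that $(c_1+5)n\leq a\leq kJ$. Using an approximation to $m$, choose a non-negative integer $k'$ such that $a'=k'\artanh(my)$ satisfies $|a'-a|\leq c_1$. Then $3k+k'\leq q$.

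\medskip\noindent\emph{The construction.}
Take a copy of $\Gamma$ for each vertex $u$ of $G$. Assign disjoint blocks of $k$ consecutive terminals to the three edges at $u$, following their cyclic order in a planar embedding of~$G$. For each edge of $G$, join its two blocks by a matching that reverses their order. Call these $3nk/2$ new edges \emph{links}. The resulting graph $G'$ is planar and has degree at most~$\Delta$. Let $F$ consist of $k'$ further terminals from each copy.

\medskip\noindent\emph{The partition function.}
The gadget is bipartite, and all its terminals are in the same class. So replacing $J$ by $-J$ changes neither its partition function nor the joint distribution of its terminals. Therefore
\[
Z(G';-J,h\mathbf 1_F)=Z(\Gamma;J,0)^n(\cosh J)^{3nk/2}(\cosh h)^{nk'}\,\Psi,
\]
where
\[
\Psi=\mathbb E\Bigl[\,\prod_{\text{links }vw}(1-x\sigma_v\sigma_w)\prod_{v\in F}(1-y\sigma_v)\Bigr]
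\]
and the expectation is over $n$ independent gadgets.

Define $\widehat\Psi$ in the same way, but replace each terminal spin of the copy for $u$ by $ms_u$, where the $s_u$ are independent uniform signs. There are at most $nq$ factors in the product, so $\widehat\Psi\geq c_2^{nq}$. Expanding the product gives at most $2^{nq}$ monomials, with coefficients of modulus at most~$1$. No terminal occurs twice in a monomial. By Proposition~\ref{prop:gadget}, the two expectations of each monomial differ by at most $(c_2/2)^{nq}/2$. Hence $|\Psi-\widehat\Psi|\leq\widehat\Psi/2$, and so $|\log(\Psi/\widehat\Psi)|\leq1$.

For $s=\pm1$ we have $1-zs=\sqrt{1-z^2}\,e^{-s\artanh z}$. This gives
\[
\widehat\Psi=2^{-n}(1-x^2m^4)^{3nk/4}(1-m^2y^2)^{nk'/2}\,S,\qquad
S=\sum_s\exp\Bigl(-a\sum_{uv\in E(G)}s_us_v-a'\sum_us_u\Bigr).
\]
By \eqref{eq:ground} and the choice of $k'$,
\[
\bigl|\log S-a\bigl(4\alpha(G)-n/2\bigr)\bigr|\leq(c_1+1)n .
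\]

We can approximate $m$ and $Z(\Gamma;J,0)$ with any inverse-polynomial relative error. So we can evaluate $a$ and all the prefactors above, accurately enough that they contribute a total error of at most $1$ to $4a\,\alpha(G)$. The number given in the third stage then determines $4a\,\alpha(G)$ to within
\[
2+1+1+(c_1+1)n\leq(c_1+5)n\leq a .
\]
This determines $\alpha(G)$.
\end{proof}

\subsection{Making the activity uniform}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part~(i) follows from Corollary~\ref{cor:window}. For part~(ii), let $J=-\frac14\log(\beta\gamma)$. The hypothesis $\sqrt{\beta\gamma}<b_\Delta$ is equivalent to \eqref{eq:super}. By \eqref{eq:convert}, the two-state system is an Ising model with coupling $-J$. We obtain the fields required by Lemma~\ref{lem:reduction} by attaching pendant planar graphs to~$G'$.

\medskip\noindent\emph{Case 1: $\beta\neq\gamma$.}
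Let $\lambda=(\beta/\gamma)^{\Delta/2}$ and $h=\frac14\log(\beta/\gamma)\neq0$. By \eqref{eq:convert}, the field at a vertex $v$ is $(\Delta-\deg v)h$. Apply Lemma~\ref{lem:reduction} with this~$h$. The vertices in $F$ already have the required field. We remove the field from every other vertex by raising its degree to~$\Delta$.

A \emph{block} is $K_4$ (if $\Delta=3$) or the octahedron (if $\Delta=4$), with one edge deleted. It has two vertices of degree $\Delta-1$. A \emph{tail} at $v$ is a chain of $\ell$ blocks, joined to each other and to $v$ by $\ell$ bridges at these vertices. One vertex $v'$, at the far end of the tail, has degree $\Delta-1$ and field~$h$. All other vertices of the tail have degree $\Delta$ and no field.

In zero field, correlations multiply across bridges, so the correlation between $\sigma_v$ and $\sigma_{v'}$ has modulus at most $x^\ell$. For either value of $\sigma_v$, summing over the spins of the tail therefore gives
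\[
(Z_B\cosh J)^\ell\cosh h\cdot(1+\delta),\qquad|\delta|\leq x^\ell,
\]
where $Z_B$ is the zero-field partition function of a block.

Attach $\Delta-\deg v$ tails to each $v\notin F$, and call the resulting planar graph $G''$. For a suitable $\ell=O(\log N)$, the ratio of $Z_{\beta,\gamma,\lambda}(G'')$ to $Z(G';-J,h\mathbf 1_F)$ is within a factor $e^{1/2}$ of a quantity that we can compute. So a factor-$2$ approximation to $Z_{\beta,\gamma,\lambda}(G'')$ determines $\alpha(G)$. The same is true if $\lambda$ is replaced by a sufficiently close rational, which gives the version in which $\lambda$ is part of the input.

\medskip\noindent\emph{Case 2: $\beta=\gamma$.}
Here we use a very small uniform field, and amplify it with trees. Let $g(z)=\artanh(x\tanh z)$. By \eqref{eq:super}, $(\Delta-1)g'(0)=(\Delta-1)x>1$. So there are constants $\eta>0$ and $c>1$ such that $(\Delta-1)g'\geq c$ on $[-\eta,\eta]$.

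Run the first stage of Lemma~\ref{lem:reduction}, with constants $y_-\leq x\tanh(\eta/2)$ and $y_+\geq x$, to obtain~$N$. Let $\lambda=1+1/N$. Every vertex then has field $h_0=\frac12\log\lambda\leq1/(2N)$. We may assume that $n$ is large enough that $h_0\leq\eta$.

The effective field $z_j$ at the root of a complete $(\Delta-1)$-ary tree of depth $j$ satisfies
\[
z_0=h_0,\qquad z_{j+1}=h_0-(\Delta-1)g(z_j).
\]
As long as $z_0,\dots,z_j$ lie in $[-\eta,\eta]$, we have $|z_{j+1}-z_j|\geq c^jh_0$. Hence $|z_j|>\eta$ for some $j=O(\log N)$. By numerical evaluation, we can find a $j=O(\log N)$ with $|z_j|\geq\eta/2$. The tree of this depth has polynomial size.

Joining its root to a vertex $v$ multiplies the weight of a configuration by $Te^{h\sigma_v}$, where $h=-g(z_j)$ and $T$ can be computed in polynomial time. Note that $y_-\leq\tanh|h|\leq y_+$. Run the second stage of Lemma~\ref{lem:reduction} with this $h$, and attach a tree to each vertex of~$F$. The resulting graph $G''$ is planar and has degree at most~$\Delta$. The fields $h_0$ on the $N$ vertices of $G'$ change its partition function by a factor of at most $e^{Nh_0}\leq e^{1/2}$. So, once again, a factor-$2$ approximation to $Z_{\beta,\gamma,\lambda}(G'')$ determines $\alpha(G)$.
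\end{proof}

\begin{thebibliography}{99}

\bibitem{ABF} M.~Aizenman, D.~J. Barsky and R.~Fern\'andez. The phase transition in a general class of Ising-type models is sharp. \emph{J. Stat. Phys.} 47, 1987.

\bibitem{Barahona} F.~Barahona. On the computational complexity of Ising spin glass models. \emph{J. Phys. A} 15, 1982.

\bibitem{CCK} D.~Chelkak, D.~Cimasoni and A.~Kassel. Revisiting the combinatorics of the 2D Ising model. \emph{Ann. Inst. Henri Poincar\'e D} 4, 2017.

\bibitem{DSS} J.~Ding, J.~Song and R.~Sun. A new correlation inequality for Ising models with external fields. \emph{Probab. Theory Related Fields} 186, 2023.

\bibitem{Eppstein} D.~Eppstein. Subgraph isomorphism in planar graphs and related problems. \emph{J. Graph Algorithms Appl.} 3, 1999.

\bibitem{GSV} A.~Galanis, D.~\v Stefankovi\v c and E.~Vigoda. Inapproximability of the partition function for the antiferromagnetic Ising and hard-core models. \emph{Combin. Probab. Comput.} 25, 2016.

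\bibitem{GJM} L.~A. Goldberg, M.~Jerrum and C.~McQuillan. Approximating the partition function of planar two-state spin systems. \emph{J. Comput. System Sci.} 81, 2015. arXiv:1208.4987.

\bibitem{GZ} H.~Guo and X.~Zhang. Approximating spin systems on planar graphs. arXiv:2608.06172, 2026.

\bibitem{Hayes} T.~P. Hayes. A simple condition implying rapid mixing of single-site dynamics on spin systems. In \emph{FOCS}, 2006.

\bibitem{KW} M.~Kac and J.~C. Ward. A combinatorial solution of the two-dimensional Ising model. \emph{Phys. Rev.} 88, 1952.

\bibitem{KLM} W.~Kager, M.~Lis and R.~Meester. The signed loop approach to the Ising model: foundations and critical point. \emph{J. Stat. Phys.} 152, 2013.

\bibitem{LLY} L.~Li, P.~Lu and Y.~Yin. Correlation decay up to uniqueness in spin systems. In \emph{SODA}, 2013.

\bibitem{Lis} M.~Lis. Phase transition free regions in the Ising model via the Kac--Ward operator. \emph{Comm. Math. Phys.} 331, 2014.

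\bibitem{Mohar} B.~Mohar. Face covers and the genus problem for apex graphs. \emph{J. Combin. Theory Ser. B} 82, 2001.

\bibitem{Onsager} L.~Onsager. Crystal statistics I. A two-dimensional model with an order-disorder transition. \emph{Phys. Rev.} 65, 1944.

\bibitem{SST} A.~Sinclair, P.~Srivastava and M.~Thurley. Approximation algorithms for two-state anti-ferromagnetic spin systems on bounded degree graphs. \emph{J. Stat. Phys.} 155, 2014.

\bibitem{SS} A.~Sly and N.~Sun. Counting in two-spin models on $d$-regular graphs. \emph{Ann. Probab.} 42, 2014.

\bibitem{Weitz} D.~Weitz. Counting independent sets up to the tree threshold. In \emph{STOC}, 2006.

\bibitem{YZ} Y.~Yin and C.~Zhang. Approximate counting via correlation decay on planar graphs. In \emph{SODA}, 2013.

\end{thebibliography}

\end{document}
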